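\documentclass[12pt, letterpaper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\db}{\bar\partial}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\avg}{avg}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]

\title{The Weyl remainder of almost every translation surface}
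\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Weyl's law with remainder $O(\lambda^{3/5+\epsilon})$ for almost every surface in the $SL_2(\RR)$-orbit of any translation surface. The exponent is below the classical value $2/3$, and below the best one known for the Gauss circle problem. The proof rests on the fact that translations commute with the Laplacian up to an operator of finite rank carried by the cone points.
\end{abstract}

\section{Introduction}

This paper concerns the eigenvalues $\lambda_j^2$ of the Friedrichs Laplacian on a compact translation surface $X$, that is, a closed connected surface glued from Euclidean polygons by translations. The metric is flat away from finitely many cone points with angles in $2\pi\mathbb N$. We write
\[
N_X(\lambda)=\#\{j:\lambda_j<\lambda\}=\frac{|X|}{4\pi}\lambda^2+R_X(\lambda).
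\]

In genus one, bounding $R_X$ is the lattice point problem for an ellipse. The remainder is conjectured to be $O(\lambda^{1/2+\epsilon})$. The classical exponent, due to Sierpi\'nski and van der Corput, is $2/3$, and going below it requires cancellation in the Poisson summation formula.

In higher genus the cone points diffract and there is no such formula. A wave packet followed for a time $T$ has width at least $(T/\lambda)^{1/2}$, so a typical packet has struck a cone point by the time $T=\lambda^{1/3}$. This is exactly the time that corresponds to the exponent $2/3$. To pass that exponent one must therefore find cancellation among waves that have already been diffracted. We do this for almost every surface.

\begin{theorem*}
Let $X$ be any compact translation surface. For almost every $A\in SL_2(\RR)$ and every $\epsilon>0$,
\[
N_{AX}(\lambda)=\frac{|X|}{4\pi}\lambda^2+O(\lambda^{3/5+\epsilon}),\qquad\lambda\to\infty .
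\]
\end{theorem*}

The key idea comes from Yang's work on the Aharonov--Bohm propagator \cite{Yang}, which adapts the moving cone point method of Ford, Hassell and Hillairet \cite{FHH}. The commutator of an infinitesimal translation with the Hamiltonian is supported at the singular points, and so has finite rank. In those papers it is inserted in Duhamel's formula to compute a diffracted wave. We use it to avoid computing any. It shows that separating the states by direction of propagation costs only a perturbation of rank $O(\log^2\lambda)$ for each cut. The counting function of each piece, viewed as a function of the metric, has its Fourier transform in a thin plank on a cone in $\RR^3$. The decoupling theorem of Bourgain and Demeter \cite{BD} then supplies the cancellation.

For the lattice point problem, Huxley \cite{Hux} obtained the exponent $131/208=0.6298\ldots$. For the circle this was improved by Li--Yang \cite{LY}; see also \cite{CGZZ}. The smallest exponent we have seen announced is Wang's $293/470=0.6234\ldots$ \cite{Wang}. Averages of the remainder over flat tori were studied by Petridis--Toth \cite{PT}. On flat surfaces with cone points, singularities of the wave trace at a fixed time were computed by Hillairet \cite{Hil} and in \cite{FHH}. For polygons, Frank--Larson \cite{FL} proved three-term asymptotics for Riesz means of order greater than one. We know of no published power saving for $R_X$ on general surfaces of genus at least two.

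Several of our tools are borrowed. The unitary operator of Section \ref{sec:comm} is a version of one introduced by Forni \cite{Forni}. Passing from a commutator of finite rank to blocks of low numerical rank by rational approximation is familiar in numerical linear algebra \cite{New,BT}, as is the hierarchical splitting of a matrix \cite{Hack}. Lemma \ref{support} is a case of the support theorem for the Weyl functional calculus \cite{And}.

What is new here is a pointwise bound below $2/3$ in every genus, together with a method that reaches times beyond $\lambda^{1/3}$. We do not obtain the exponent $1/2$, and the theorem says nothing about a prescribed surface.

\section{Preliminaries}

Let $\Sigma$ be the set of cone points; on a torus we mark one point. A positive definite symmetric matrix $g$ defines a flat metric in the translation charts, and $AX$ is isometric to $X$ with $g=A^{\mathsf T}A$. We write $N_g$ and $R_g$ accordingly, and fix a compact set $\cG$ of metrics with determinant one.

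Throughout, $\Lambda$ is large. We write $a\lessapprox b$ if $a\le C_\epsilon\Lambda^\epsilon b$ for every $\epsilon>0$, and call a quantity \emph{negligible} if it is $O(\Lambda^{-N})$ for every $N$. The letter $\Omega$ denotes a compact set of positive definite matrices, which may be enlarged from one step to the next. Constants may depend on $X$, $\cG$ and $\Omega$.

Let $n(Q)$ be the number of eigenvalues below $\Lambda^2$ for the metric $Q^{-1}$. By scaling,
\[
N_g(\lambda)=n\big((\Lambda/\lambda)^2g^{-1}\big).
\]
We call $\Gamma_g=\{(\Lambda/\lambda)^2g^{-1}:\Lambda/2\le\lambda\le4\Lambda\}$ the \emph{ray} of $g$, and assume that $\Omega$ contains a neighborhood of all rays with $g\in\cG$.

Fix a real even Schwartz function $\varphi$ with $\hat\varphi=1$ on $[-1,1]$ and $\hat\varphi$ supported in $[-2,2]$. Put
\[
\varphi_T(x)=T\varphi(Tx),\qquad \Psi(x)=\int_{-\infty}^x(\varphi_2-\varphi_1).
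\]
Then $\Psi$ is a Schwartz function and $\hat\Psi$ is supported in $1\le|t|\le4$.

\subsection*{Closed geodesics}
For $z\in X\setminus\Sigma$, let $\cV(z)$ be the set of $v\in\RR^2\setminus\{0\}$ such that the segment from $z$ with displacement $v$ avoids $\Sigma$ and ends at $z$. Let $\cA(v)$ be the area of $\{z:v\in\cV(z)\}$. This set is a union of maximal cylinders $\cC$. Sums over $v$ run over the vectors with $\cA(v)>0$.

By Masur's theorem \cite{Mas}, there are $O(L^2)$ saddle connections of length at most $L$. Each cylinder is bounded by one that is no longer than its circumference. Hence, counting multiples,
\begin{equation}\label{masur}
\#\{(v,\cC):|v|\le L\}\lesssim L^2,\qquad \sum_{(v,\cC):\,|v|\le L}|v|^{-1}\lesssim L .
\end{equation}

Given $1\le T\le\Lambda^{1/3}$, put
\begin{equation}\label{param}
\delta=(\Lambda T)^{-1/2},\quad U=\Lambda\delta,\quad\text{so that}\quad U\delta=T^{-1},\quad TU^2=\Lambda,\quad \delta T^2\le1,\quad U\ge T.
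\end{equation}
A direction is a unit vector $\omega$ up to sign. Define
\[
|v|_\omega=\max\big(|v|/T,\ U|v\wedge\omega|\big),\qquad s(\omega)=\min\big(1,\ \min_v|v|_\omega\big).
\]
Since $U\delta=1/T$, the function $s$ changes by a bounded factor when $\omega$ moves by $O(\delta)$.

\begin{lemma}\label{sums}
Let $\omega$ run over a $\delta$-separated set of directions, and write $v\sim\omega$ if $|v|\lesssim T$ and the direction of $v$ is within $\delta$ of $\omega$. Then
\[
\sum_\omega s(\omega)^{-2}\lessapprox\delta^{-1},\qquad \sum_\omega\Big(\sum_{v\sim\omega}\cA(v)\Big)^2\lessapprox T^2 .
\]
\end{lemma}
\begin{proof}
Let $\eta<1$. A vector $v$ satisfies $|v|_\omega\le\eta$ only if $|v|\le\eta T$, and then for $O(1+\eta T/|v|)$ of the directions. By \eqref{masur}, $s(\omega)\le\eta$ for $O(\eta^2T^2)$ directions. Since $s\gtrsim1/T$ and $T^2\le\delta^{-1}$, the first bound follows.

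For dyadic $d\ge\Lambda^{-10}$, let $m_d(z,\omega)$ count the $v\in\cV(z)$ with $v\sim\omega$ for which $z$ is at distance between $d$ and $2d$ from the boundary of the corresponding cylinder. A closed geodesic through $z$ in another direction must leave this cylinder. So the directions counted are separated by $\gtrsim d/T$, and there are $O(1+\delta T/d)$ of them. A cylinder of circumference $\ell\lesssim T$ contributes $O(T/\ell)$ vectors, on a set of area $O(\min(1,d\ell))$. By Cauchy--Schwarz and \eqref{masur},
\[
\sum_\omega\Big(\int m_d\,dz\Big)^2\lesssim\Big(1+\frac{\delta T}{d}\Big)\sum_{\cC}\frac{T^2}{\ell^2}\min(1,d\ell)\lesssim\sum_{\cC}\frac{T^2}{\ell^2}(1+\delta T\ell)\lessapprox T^2 .
\]
We sum over the $O(\log\Lambda)$ values of $d$. Points closer than $\Lambda^{-10}$ to the boundary contribute $O(T^3\Lambda^{-10})$ to $\sum\cA(v)$.
\end{proof}

\subsection*{Short times}
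Fix $t_0>0$ much smaller than every saddle connection, for all the metrics considered. Let $\psi_j$ be orthonormal eigenfunctions.

\begin{lemma}\label{short}
Uniformly in $x\in X$ and $g\in\cG$,
\[
\sum_{\mu\le\lambda_j\le\mu+1}|\psi_j(x)|^2\lesssim1+\mu,\qquad \varphi_{t_0}*N_g(\lambda)=\frac{|X|}{4\pi}\lambda^2+O(1).
\]
\end{lemma}
\begin{proof}
Let $f$ be even with $\hat f$ supported in $[-2t_0,2t_0]$. By finite speed of propagation, $\sum f(\lambda_j)|\psi_j(x)|^2$ equals the corresponding kernel on the plane or on a cone of angle $2\pi m$. At distance $r$ from the tip this kernel is \cite{CT}
\[
\frac1{2\pi m}\int_0^\infty f(\mu)\sum_{k\in\mathbb Z}J_{|k|/m}(\mu r)^2\,\mu\,d\mu .
\]
The function $J_\nu^2+2\sum_{j\ge1}J_{\nu+j}^2$ has derivative $2\nu J_\nu^2/r$. It is therefore at most $2\nu\int_0^\infty J_\nu^2\,dr/r=1$ for $\nu>0$, and it equals $1$ for $\nu=0$. So the sum over $k$ is at most $2m$, and a suitable $f\ge0$ gives the first bound.

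The integral over the cone of the difference between the conic and planar kernels is an even distribution acting on $\hat f$. By scaling it is homogeneous of degree zero, so the integral is a constant multiple of $f(0)$. Taking $f=\varphi_{t_0}*1_{[-\lambda,\lambda]}$ gives the second statement.
\end{proof}

\subsection*{Decoupling}
We identify $\RR^3$ with the symmetric $2\times2$ matrices, paired by the trace. The matrices of rank one form a circular cone. For a direction $e$ define the plank
\[
\Pi(e,h,\delta)=\big\{\Xi:\ h|\Xi(e,e)|\asymp1,\ \ h|\Xi(e,e^\perp)|\lesssim\delta,\ \ h|\Xi(e^\perp,e^\perp)|\lesssim\delta^2\big\}.
\]
We use the following rescaled form of \cite[Theorem 1.2]{BD}. If $e$ runs over a $\delta$-separated set and $\hat F_e$ is supported in $\Pi(e,h,\delta)$, then
\[
\Big\|\sum_eF_e\Big\|_{L^6(\RR^3)}\le C_\epsilon\delta^{-\epsilon}\Big(\sum_e\|F_e\|_{L^6(\RR^3)}^2\Big)^{1/2}.
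\]

Suppose $\Lambda^{-2}\le h\lesssim\delta^2$ and $\delta\le\Lambda^{-1/4}$. Call $F$ \emph{adapted} to $(e,h,\delta)$ if it is supported in a fixed compact set, is $O(\Lambda^C)$, and for every $\epsilon>0$ the $L^1$ norm of $\hat F$ outside $\Pi(e,h,\Lambda^\epsilon\delta)$ is negligible. Splitting the directions into $O(\Lambda^\epsilon)$ sparser families, we obtain for adapted functions
\begin{equation}\label{dec}
\Big\|\sum_eF_e\Big\|_{L^6}\lessapprox1+\Big(\sum_e\sup|F_e|^2\Big)^{1/2}.
\end{equation}

To pass to rays, define
\[
M_hF(g)=\sup_{Q\in\Omega}|F(Q)|\big(1+\dist(Q,\Gamma_g)/h\big)^{-3}.
\]
Suppose that $h\le\Lambda^{-1}$, that $F=O(\Lambda^C)$, and that $\hat F$ is supported in $|\Xi|\lesssim1/h$ up to a part with negligible $L^1$ norm. Then $|F|^6$ is bounded by its rapidly decaying averages at scale $h$, so
\[
M_hF(g)^6\lesssim1+h^{-3}\int_{\Omega'}|F|^6\big(1+\dist(Q,\Gamma_g)/h\big)^{-18}dQ
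\]
for a slightly larger set $\Omega'$. The weight has integral $O(h^2)$ in $g$. Hence
\begin{equation}\label{max}
\|M_hF\|_{L^6(\cG)}\lesssim1+h^{-1/6}\|F\|_{L^6(\Omega')}.
\end{equation}
The same holds with the metric $Q^{-1}$ as the variable, since inversion maps rays to rays.

\section{The Friedrichs extension and the commutator}\label{sec:comm}

Here we use the original metric of $X$. The form domain is $H^1(X)$, in which $C_c^\infty(X\setminus\Sigma)$ is dense. Put $\partial=\partial_x-i\partial_y$ and $\db=\partial_x+i\partial_y$. By density, for $\alpha,\beta\in H^1$,
\begin{equation}\label{parts}
\la\partial\alpha,\beta\ra=-\la\alpha,\db\beta\ra,\qquad
\la\partial\alpha,\partial\beta\ra=\la\db\alpha,\db\beta\ra=\la\nabla\alpha,\nabla\beta\ra .
\end{equation}
Let $\cH$ be the space of $H^1$ functions of mean zero, with inner product $(u,v)=\la\nabla u,\nabla v\ra$. Define operators on $\cH$ by
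\[
(Ku,v)=\la u,v\ra,\qquad (Su,v)=\la\db u,\partial v\ra .
\]
Thus $K$ is the inverse of the Laplacian, and it is Hilbert--Schmidt by Lemma \ref{short}. In the plane, $S$ would be the Fourier multiplier $(\xi_1+i\xi_2)^2/|\xi|^2$.

The next proposition is our counterpart of the commutator formula in \cite[Section 4]{Yang}.

\begin{proposition}\label{comm}
There is a unitary operator $W$ on $\cH$ such that $\partial Wu=\db u$ on a closed subspace of finite codimension, and such that $S-W$ and $[K,W]$ have finite rank.
\end{proposition}
\begin{proof}
By \eqref{parts}, $\partial$ and $\db$ are isometries from $\cH$ into $L^2$. The orthogonal complement of $\Ran\partial$ consists of the $F\in L^2$ that are holomorphic on $X\setminus\Sigma$. For such $F$, the form $F\,dz$ is square integrable and extends across $\Sigma$. So this complement has dimension equal to the genus. The complement of $\Ran\db$ is its complex conjugate.

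It follows that $\partial^{-1}\db$ is an isometry between two closed subspaces of $\cH$ of the same finite codimension. We extend it to a unitary $W$. On the first subspace $Su=Wu$.

Let $u\in\cH$ and $f=Ku$, so that $\db\partial f=-u$ on $X\setminus\Sigma$. After finitely many linear conditions on $u$, we have $u=\db\alpha$ with $\alpha\in\cH$. Then $\partial f+\alpha$ is holomorphic and in $L^2$, and finitely many further conditions make it vanish. The same applies to $\db f$. Thus $\partial Ku,\db Ku\in H^1$ for all $u$ in a closed subspace of finite codimension.

Take $u,u'$ in this subspace, and put $f=Ku$, $f'=Ku'$. By \eqref{parts},
\[
(SKu,u')=\la\db f,\partial u'\ra=\la\db\db f,\db\partial f'\ra,\qquad
(KSu,u')=\la\db u,\partial f'\ra=\la\partial\db f,\partial\partial f'\ra .
\]
These agree, by \eqref{parts} with $\alpha=\db f$ and $\beta=\partial f'$. Hence $[K,S]$ has finite rank, and so does $[K,W]$.
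\end{proof}

Write a positive definite form as $Q(\xi)=p|\xi|^2+\re\big(\bar q(\xi_1+i\xi_2)^2\big)$, with $p>|q|$. The Dirichlet form of the metric $Q^{-1}$ is then represented on $\cH$ by $p+\re(\bar qS)$, where $\re$ of an operator is its self-adjoint part. Let $n_+$ denote the number of positive eigenvalues, and put $\cK=\Lambda^2K$. The min-max principle gives
\begin{equation}\label{pencil}
n(Q)=n_+\big(\cK-p-\re(\bar qW)\big)+O(1).
\end{equation}

\section{Cutting the circle of directions}

Let $M$ be a power of two with $\Lambda^{2/3}\le M<2\Lambda^{2/3}$. We choose a cut point within $1/(10M)$ of each $M$-th root of unity. These points determine a binary tree of half-open arcs $J$, whose lengths on level $j$ are comparable to $2^{-j}$. Put $P_J=1_J(W)$.

\begin{lemma}\label{lowrank}
The cut points can be chosen so that each $[K,P_J]$ is within $O(\Lambda^{-20})$, in norm, of an operator of rank at most $r$, where $r\lesssim\log^2\Lambda$.
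\end{lemma}
\begin{proof}
Let $\gamma=\Lambda^{-50}$. Near each root of unity there are $\gtrsim1/(\gamma M)$ disjoint arcs $E$ of length $2\gamma$. One of them satisfies $\|K1_E(W)\|_{HS}^2\lesssim\gamma M$. We call it a gap and cut at its midpoint.

Away from its endpoints, the indicator of a proper arc $J$ is $\frac12(1+\sgn x(w))$, where $x(w)=\frac12(\re(\bar w_Jw)-c_J)$ and $w_J$ is the midpoint of $J$. Here $|x|\le1$, and $|x|\ge\gamma^2$ outside the two gaps at the ends of $J$. Following Newman \cite{New}, put
\[
\pi(x)=\prod_{j=0}^k(x+2^{-j}),\qquad \sigma(x)=\frac{\pi(x)^m-\pi(-x)^m}{\pi(x)^m+\pi(-x)^m},
\]
where $2^{-k}\le\gamma^2$, $m$ is even, and $k,m$ are large multiples of $\log\Lambda$. For $\gamma^2\le x\le1$, one factor of $|\pi(-x)/\pi(x)|$ is at most $1/3$ and the others are at most $1$. Hence $|\sigma|\le1$ on $\RR$, and $|\sigma-\sgn|\le2\cdot3^{-m}$ for $\gamma^2\le|x|\le1$. Therefore
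\[
[K,P_J]=\tfrac12[K,\sigma(x(W))]+O(\Lambda^{-20}).
\]

The commutator $[K,x(W)]$ has bounded rank. So the commutator of $K$ with a polynomial of degree $d$ in $x(W)$ has rank $O(d)$. The identity $[K,B^{-1}]=-B^{-1}[K,B]B^{-1}$ extends this to rational functions, and $\sigma$ has degree $O(\log^2\Lambda)$.
\end{proof}

We now replace \eqref{pencil} by a finite matrix. The operator $\cK$ is the sum of its diagonal blocks $P_J\cK P_J$ on the last level and of the blocks
\[
P_{J'}\cK P_{J''}=P_{J'}[P_{J'},\cK]P_{J''}
\]
and their adjoints, where $J',J''$ are the two halves of an arc. Replace each such off-diagonal block by an operator of rank at most $r$ between the same spaces, using Lemma \ref{lowrank}. In the diagonal blocks, discard the eigenvalues below $\Lambda^{-18}$. This gives a self-adjoint $\cK'$ of rank $O(\Lambda^C)$ with $\|\cK-\cK'\|\lesssim\Lambda^{-17}$.

Divide the smallest arcs into $O(\Lambda^{17})$ pieces of length at most $\Lambda^{-17}$, with spectral projections $P_k$ for $W$. Choose unit vectors $\xi_k$ whose squares, as complex numbers, lie in the respective pieces. The space $Z=\sum_kP_k\Ran\cK'$ has dimension $O(\Lambda^C)$ and is invariant under $\cK'$ and all $P_k$. For every symmetric matrix $Q$ put
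\[
B(Q)=\cK'-\sum_kQ(\xi_k)P_k\quad\text{on }Z,\qquad n'(Q)=n_+(B(Q)).
\]
For $Q\in\Omega$ the same expression is negative on $Z^\perp$. So by \eqref{pencil},
\begin{equation}\label{sandwich}
n'(Q+\Lambda^{-10}I)-C\le n(Q)\le n'(Q-\Lambda^{-10}I)+C,\qquad Q\in\Omega .
\end{equation}

Let $B_J(Q)$ be the compression of $B(Q)$ to $P_JZ$, and let $n_J=n_+(B_J)$. If $J$ has halves $J',J''$, then $e_J=n_J-n_{J'}-n_{J''}$ satisfies $|e_J|\le2r$ everywhere. For any chosen level,
\begin{equation}\label{tree}
n'=\sum_{J\text{ on that level}}n_J+\sum_{J\text{ on earlier levels}}e_J .
\end{equation}

Functions of $Q$ will be convolved in the variable $p$, that is, in the direction of $I$. Thus
\[
(\varphi_{2/h}-\varphi_{1/h})*n_J=\Tr\Psi(B_J/h).
\]
Let $\xi_J$ be a unit vector whose square is the midpoint of $J$.

\begin{lemma}\label{support}
The Fourier transform of $Q\mapsto\Tr\Psi(B_J(Q)/h)$ is supported in the set of $t\,\Xi/h$ with $1\le|t|\le4$ and $\Xi$ in the convex hull of those $\xi_k\otimes\xi_k$ that belong to $J$. In particular, if $J$ has length $O(\delta)$ with $\delta$ small, it is supported in $\Pi(\xi_J,h,\delta)$.
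\end{lemma}
\begin{proof}
Write $\Psi$ as a Fourier integral. With $\cK'_J$ the compression of $\cK'$, the Lie product formula gives
\[
e^{itB_J/h}=\lim_{N\to\infty}\Big(e^{it\cK'_J/(hN)}\sum_ke^{-itQ(\xi_k)/(hN)}P_k\Big)^N .
\]
The expression under the limit is a trigonometric polynomial in $Q$. Its frequencies are $-t/h$ times averages of the $\xi_k\otimes\xi_k$. The convergence is bounded and pointwise, so it preserves the Fourier support.
\end{proof}

\section{The fine scales}

We first bound the number of states of one block in a short spectral window.

\begin{lemma}\label{count}
Let $T,\delta,U$ be as in \eqref{param}, let $J$ have length $O(\delta)$, and let $Q\in\Omega$. If $\omega$ is the direction of $Q\xi_J$, then $B_J(Q)$ has $\lessapprox U/(Ts(\omega))$ eigenvalues in $[-\delta^2,\delta^2]$.
\end{lemma}
\begin{proof}
By Proposition \ref{comm} and Lemma \ref{lowrank}, the span of these eigenvectors has a subspace $Y$ of codimension $O(r)$ on which
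\[
\|(\cK-p-\re(\bar qS))u\|_{\cH}\lesssim\delta^2\|u\|_{\cH},\qquad
\|\db u-w_J\partial u\|_{L^2}\lesssim\delta\|u\|_{\cH}.
\]
The first inequality implies $\|u\|_\cH\lesssim\Lambda\|u\|_{L^2}$. The operator $\db-w_J\partial$ is a multiple of the derivative along $\xi_J^\perp$. Choose coordinates that are orthonormal for $Q^{-1}$, with $\partial_2$ parallel to $\xi_J^\perp$. Then $\partial_1$ has direction $\omega$, and in $L^2$ norms
\begin{equation}\label{quasi}
(\partial_1^2+\partial_2^2+\Lambda^2)u=\operatorname{div}F,\qquad \|F\|\lesssim T^{-1}\|u\|,\qquad\|\partial_2u\|\lesssim U\|u\| .
\end{equation}

\emph{An estimate on a rectangle.} Consider a rectangle with sides $\ell_1,\ell_2$ along the axes. Let $\beta(x_2)$ be a bump function of integral one adapted to the second side, and put $\bar u=\int u\beta\,dx_2$. Then $\|u-\bar u\|\lesssim\ell_2\|\partial_2u\|$, and
\[
\bar u''+\Lambda^2\bar u=G_1'+G_2,\qquad G_1=\int F_1\beta\,dx_2,\quad G_2=\int(\partial_2u-F_2)\beta'\,dx_2 .
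\]
A particular solution is $\int_0^{x_1}\big(\cos\Lambda(x_1-t)\,G_1(t)+\Lambda^{-1}\sin\Lambda(x_1-t)\,G_2(t)\big)dt$. So in $L^2$ of the rectangle, the distance from $u$ to the span of $e^{\pm i\Lambda x_1}$ is
\begin{equation}\label{rect}
\lesssim\ell_2\|\partial_2u\|+\ell_1\|F\|+\frac{\ell_1}{\Lambda\ell_2}\big(\|\partial_2u\|+\|F\|\big).
\end{equation}

\emph{Integration over $X$.} Let $\kappa$ be a small constant, and consider the norm $|v|_*=\max(|v_1|/(\kappa T),U|v_2|)$. Let $d(x)$ be the smaller of $\kappa$ and the distance from $x$ to $\Sigma$ in the associated path metric. The map $v\mapsto x+v$ immerses $\{|v|_*<d(x)\}$ in $X\setminus\Sigma$. Put $D_x=\{|v|_*<d(x)/100\}$. Since $TU^2=\Lambda$, \eqref{rect} gives
\[
\avg_{D_x}|u|^2\lesssim|L_x^+u|^2+|L_x^-u|^2+\kappa^2\avg_{D_x}\big(U^{-2}|\partial_2u|^2+T^2|F|^2\big).
\]
Here functions are pulled back to $D_x$, and $L_x^\pm u$ are the coefficients of $u$ in a basis of the span of $e^{\pm i\Lambda x_1}$ that is orthonormal for the averaged inner product.

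The function $d$ is $1$-Lipschitz, and $(x,v)\mapsto(x+v,-v)$ preserves measure.~Hence for $G\ge0$,
\[
\int_{d>2\Lambda^{-10}}G\lesssim\int_{d>\Lambda^{-10}}\avg_{D_x}G\,dx\lesssim\int_XG .
\]
By the embedding $H^1\subset L^4$, the set $\{d\le2\Lambda^{-10}\}$ carries a fraction $o(1)$ of the mass of $u$. For small $\kappa$ we can thus absorb the last term by \eqref{quasi}, and we get
\[
\|u\|^2\lesssim\int_{d>\Lambda^{-10}}\big(|L_x^+u|^2+|L_x^-u|^2\big)dx,\qquad u\in Y .
\]
Sum this over an $L^2$-orthonormal basis of $Y$. If $\mu(x)$ is the maximal multiplicity of the immersion of $D_x$, Bessel's inequality yields
\[
\dim Y\lesssim\int_{d>\Lambda^{-10}}\frac{\mu(x)}{|D_x|}\,dx\lesssim\Big(\frac UT+\log\Lambda\Big)\sup\mu .
\]
We used that $|D_x|\asymp d(x)^2T/U$, and that $\{d\le t\}$ has area $O(t^2T/U)$ for $t<\kappa$.

\emph{The multiplicity.} If two points of $D_x$ have the same image, their difference is a period of the immersion of $\{|v|_*<d(x)\}$, and lies in $\cV(x)$. Two independent such periods would extend the immersion to a doubly periodic one of $\RR^2$. A torus would then cover the noncompact surface $X\setminus\Sigma$, which is impossible. So each fiber lies on a line. Its points are $\gtrsim s(\omega)$ apart in $|\cdot|_*$, since $|\cdot|_*\asymp|\cdot|_\omega$. Hence $\mu\lesssim1/s(\omega)$.
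\end{proof}

This bound depends on the direction of $Q\xi_J$, which moves with $Q$. We therefore regroup the blocks by that direction and decouple in the variable $Q^{-1}$.

\begin{lemma}\label{invert}
Let $\Lambda^{-2}\le h\lesssim\delta^2$ and $\delta\le\Lambda^{-1/4}$. Let $J$ run over a level with arcs of length $\asymp\delta$, and let $f_J=O(\Lambda^C)$ have Fourier support in $\Pi(\xi_J,h,\delta)$. Let $\omega$ run over a maximal $\delta$-separated set of directions. Suppose that $|f_J(Q)|\le m(\omega)$ whenever $Q$ lies in a fixed neighborhood of $\Omega$ and the direction of $Q\xi_J$ is within $2\delta$ of $\omega$. Then
\[
\Big\|\sum_Jf_J\Big\|_{L^6(\Omega)}\lessapprox1+\Big(\sum_\omega m(\omega)^2\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Take a smooth partition of unity $\chi_\omega$ on directions at scale $\delta$, with $\chi_\omega$ supported within $2\delta$ of $\omega$. Take also a cutoff $\chi_0$ equal to $1$ on the inverses of the elements of $\Omega$. For positive definite $g$ put
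\[
F_\omega(g)=\chi_0(g)\sum_J\chi_\omega(g^{-1}\xi_J)f_J(g^{-1}).
\]
For each $g$ only $O(1)$ terms are nonzero, so $|F_\omega|\lesssim m(\omega)$. By \eqref{dec}, it suffices to show that each term is adapted to $(\omega,h,\delta)$.

If the term is not identically zero, then $\omega$ and $e=\xi_J^\perp$ are uniformly transversal. Use the coordinates
\[
a=g(\omega,\omega),\qquad b=g(\omega,e),\qquad c=g(e,e),\qquad D=ac-b^2 .
\]
The vector $g^{-1}\xi_J$ is parallel to $\omega-(b/c)e$. So $b=\delta b'$ with $b'=O(1)$ on the support, and both cutoffs have bounded derivatives in $(a,b',c)$.

Let $\delta_1=\Lambda^\epsilon\delta$. Multiplying by a smooth cutoff, we write $f_J(Q)$ near $\Omega$ as a negligible error plus a superposition, of total mass $O(\Lambda^C)$, of waves $e^{i\Tr(\Xi Q)}$ with $\Xi\in\Pi(\xi_J,h,\delta_1)$. The error has negligible derivatives too. The components of $\Xi$ in the basis $(\omega,e)$ satisfy $|\Xi_{11}|\asymp1/h$, $|\Xi_{12}|\lesssim\delta_1/h$ and $|\Xi_{22}|\lesssim\delta_1^2/h$. Moreover
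\[
\Tr(\Xi g^{-1})=\frac{\Xi_{11}}a+\frac{\Xi_{11}b^2/a-2\Xi_{12}b+\Xi_{22}a}{D}.
\]
The last fraction has all derivatives in $(a,b',c)$ of size $O(\delta_1^2/h)$, and $\delta_1^2/h\gtrsim1$.

Let $(\Xi_a,\Xi_b,\Xi_c)$ be dual to $(a,b,c)$. Integration by parts in $a$, $b'$ or $c$ shows that the Fourier transform of the term is negligible, with rapid decay, unless
\[
h|\Xi_a|\asymp1,\qquad h|\Xi_b|\le\Lambda^{3\epsilon}\delta,\qquad h|\Xi_c|\le\Lambda^{3\epsilon}\delta^2 .
\]
This region lies in $\Pi(\omega,h,\Lambda^{3\epsilon}\delta)$.
\end{proof}

Let $T_1$ be the largest number of the form $2^jt_0$ not exceeding $\Lambda^{3/10}$.

\begin{proposition}\label{fine}
The function $g\mapsto\sup_{\Lambda\le\lambda\le2\Lambda}|N_g(\lambda)-\varphi_{T_1}*N_g(\lambda)|$ has $L^6(\cG)$ norm $\lessapprox\Lambda^{3/5}$.
\end{proposition}
\begin{proof}
Choose powers of two $h_1\asymp\Lambda^{-1.295}$ and $h_2\asymp\Lambda^{-1.4}$. Put $n^h=\varphi_{1/h}*n'$ and $f_h=n^{h/2}-n^h$.

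\emph{Intermediate scales.} For dyadic $h_2<h\le h_1$, let $T=\min(1/(\Lambda h),\Lambda^{1/3})$ and define $\delta,U$ by \eqref{param}. Then $h\le\delta^2$. Apply \eqref{tree} on a level with arcs of length $\asymp\delta$, and convolve each term with $\varphi_{2/h}-\varphi_{1/h}$.

Lemma \ref{count}, applied at the points $Q+k\delta^2I$ with $|k|\le\Lambda^\epsilon$, gives
\[
|\Tr\Psi(B_J(Q)/h)|\lessapprox U/(Ts(\omega)),
\]
where $\omega$ is the direction of $Q\xi_J$. By Lemmas \ref{support}, \ref{invert} and \ref{sums}, the sum of these terms has $L^6(\Omega)$ norm $\lessapprox(U/T)\delta^{-1/2}$.

The terms coming from the $e_J$ are $O(r)$. Those with arcs longer than $\Lambda^{-1/4}$ contribute $\lessapprox\Lambda^{1/4}$ in total. On each of the other levels Lemmas \ref{support} and \ref{invert} give the bound $\lessapprox\delta^{-1/2}$. Therefore
\[
\|f_h\|_{L^6(\Omega)}\lessapprox(U/T)\,\delta^{-1/2}=\Lambda^{3/4}T^{-5/4}.
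\]

We now apply \eqref{max}. If $h\ge\Lambda^{-4/3}$, then $h^{-1}=\Lambda T$ and $T\gtrsim\Lambda^{0.295}$, and the resulting bound is $\Lambda^{11/12}T^{-13/12}\lesssim\Lambda^{0.598}$. If $h<\Lambda^{-4/3}$, it is $h_2^{-1/6}\Lambda^{1/3}\asymp\Lambda^{17/30}$. Hence
\begin{equation}\label{Mbound}
\|\mathcal M\|_{L^6(\cG)}\lesssim\Lambda^{3/5},\qquad\text{where }\mathcal M=\sum_{h_2<h\le h_1}M_hf_h .
\end{equation}

\emph{Scales below $h_2$.} Take $T=1/(\Lambda h_1)$. By \eqref{tree} and Lemmas \ref{count} and \ref{sums}, the variation of $n'$ over a $p$-interval of length $h_1$ in $\Omega$ is $\lessapprox U/(T\delta)=\Lambda^2h_1$. So $|\partial_pn^{h_1}|\lessapprox\Lambda^2$ on $\Omega$.

Choose a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[-1,1]$ and $\hat\chi$ supported in $[-1,1]$, and rescale it as we did $\varphi$. Since $n'$ is monotone in $p$, its variation over $[p-h_2,p+h_2]$ is at most
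\[
h_2\,|\partial_p\chi_{1/h_2}*n'|=h_2\,\Big|\partial_p\chi_{1/h_2}*\Big(n^{h_1}+\sum_hf_h\Big)\Big| .
\]
At a point within $|k|h_2$ of $\Gamma_g$, where $|k|\le\Lambda^\epsilon$, this is $\lessapprox\Lambda^2h_2+(1+|k|)^3\mathcal M(g)$. By \eqref{sandwich}, the difference $n-n^{h_2}$ is bounded by $O(1)$ plus a rapidly convergent sum of such variations. Consequently
\begin{equation}\label{onray}
\sup_{\Gamma_g}|n-n^{h_1}|\lessapprox\Lambda^{3/5}+\mathcal M(g).
\end{equation}

\emph{Scales above $h_1$.} We have $\partial_pn^{h_1}=-\Tr\varphi_{1/h_1}(B)$, and each $q$-derivative of $n^{h_1}$ is a similar trace with a bounded factor inserted. By Duhamel's formula for $e^{itB}$, the derivatives of $n^{h_1}$ of order $k$ are $O(\Lambda^Ch_1^{-k})$. Along the ray, its $k$-th derivative in $\lambda$ is thus $O(\Lambda^{C+0.295k})$. All moments of $\varphi$ of positive order vanish and $T_1\asymp\Lambda^{0.3}$, so convolution with $\varphi_{T_1}$ in $\lambda$ changes this function negligibly on $[\Lambda,2\Lambda]$. The proposition follows from \eqref{onray} and \eqref{Mbound}.
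\end{proof}

\section{The wave trace}

It remains to study the scales $T\le T_1$, where most wave packets miss the cone points.

\begin{proposition}\label{trace}
For $g\in\cG$, $\Lambda\le\lambda\le2\Lambda$ and $T=2^jt_0\le T_1$ with $j\ge0$, we have
\[
\Big|\sum_i\Psi\big(T(\lambda-\lambda_i)\big)-C_T(\lambda,g)\Big|\lessapprox T^2,
\]
where
\[
C_T(\lambda,g)=\frac{\lambda^{1/2}}{\sqrt2\,\pi^{3/2}\,T}\sum_v\frac{\cA(v)}{|v|_g^{1/2}}\,\re\Big(e^{i(\lambda|v|_g-\pi/4)}\,\hat\Psi(|v|_g/T)\Big).
\]
\end{proposition}
\begin{proof}
In this proof lengths are measured with $g$, and $H$ is its nonnegative Laplacian. Put $F(\mu)=\Psi(T(\lambda-\mu))$ and $\rho=(T/\lambda)^{1/2}\lambda^\epsilon$. We show that all errors are $O(\lambda\rho^2T)$.

\emph{Wave packets.} Take a real $w\in C_c^\infty(B(0,1))$ with $\|w\|_{L^2}=1$, and put $u^0_\xi(x)=\rho^{-1}w(x/\rho)e^{i\xi\cdot x}$. If $\dist(z,\Sigma)>20\rho$, let $u=u_{z,\xi}$ be its copy on $X$ centered at $z$. The integral of the projections onto the $u_{z,\xi}$ against $(2\pi)^{-2}dz\,d\xi$ is multiplication by a function with values in $[0,1]$, equal to $1$ farther than $21\rho$ from $\Sigma$. By Lemma \ref{short},
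\begin{equation}\label{frame}
\Tr F(\sqrt H)=(2\pi)^{-2}\iint\la F(\sqrt H)u,u\ra\,d\xi\,dz+O(\lambda\rho^2).
\end{equation}
We have $\|(H-|\xi|^2)^ku\|\lesssim(\max(|\xi|,\lambda)/\rho)^k$ for all $k$. So the spectral mass of $u$ at distance more than $\max(|\xi|,\lambda)/4$ from $\sqrt H=|\xi|$ decays rapidly. We may therefore restrict to $\xi=k\theta$ with $|\theta|=1$ and $\lambda/2\le k\le2\lambda$.

\emph{Free propagation.} For $|t|\le4T$, nonstationary phase shows that $e^{-it|D|}u^0_\xi$ is negligible, with all derivatives, outside $B(t\theta,2\rho)$. Indeed its frequencies lie within $\lambda^{\epsilon/2}/\rho$ of $\xi$, and $T\lambda^{\epsilon/2}/(\lambda\rho)=\rho\lambda^{-3\epsilon/2}$. Also $\sqrt Hu$ agrees with the copy of $|D|u^0_\xi$ up to a negligible error. To see this, cut the multiplier $|\mu|$ off smoothly to $|\mu|\asymp\lambda$. Its Fourier transform is then negligible for $|t|>\rho$, and finite speed of propagation applies.

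Call $(z,\theta)$ \emph{$\tau$-free} if at least one of the two segments of length $\tau$ from $z$ in the directions $\pm\theta$ stays farther than $10\rho$ from $\Sigma$. Along that segment we cut off the planar solution and carry it to $X$. It solves the wave equation up to a negligible error, so by the energy estimate it approximates $e^{-it\sqrt H}u$. If it meets the support of $u$, the segment can be straightened to a closed geodesic through $z$. Hence, for $|t|\le\tau\le4T$,
\begin{equation}\label{free}
\la e^{-it\sqrt H}u,u\ra=\sum_{v\in\cV(z)\cup\{0\},\ |v|\le5T}\la e^{-it|D|}u^0_\xi,u^0_\xi(\cdot-v)\ra+O(\Lambda^{-\infty}).
\end{equation}
One free side suffices, because $t\mapsto-t$ conjugates both sides and $\cV(z)=-\cV(z)$.

A term in \eqref{free} is negligible unless $|v-t\theta|\le3\rho$. Let $\nu_\tau(z,\theta)$ be the number of $v\in\cV(z)$ within $3\rho$ of $[-\tau,\tau]\theta$. For a bounded integrable function $f$ we also have
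\begin{equation}\label{radial}
\int_{\lambda/2}^{2\lambda}\big|\la f(|D|)u^0_{k\theta},u^0_{k\theta}(\cdot-v)\ra\big|\,k\,dk\lesssim\lambda\|f\|_{L^1}+O(\Lambda^{-\infty})\|f\|_{L^\infty},
\end{equation}
since $k\mapsto|k\theta+\zeta|$ has derivative at least $1/2$ when $|\zeta|\le\lambda/8$.

\emph{Packets that are not free.} Let $\cB_\tau$ be the set of pairs that are not $\tau$-free. It is empty for $\tau=t_0$, because one of the two segments leads away from the nearest cone point. We claim that
\begin{equation}\label{bad}
\int_{\cB_\tau}(1+\nu_\tau)\,dz\,d\theta\lesssim\rho^2\tau^2 .
\end{equation}

For a pair in $\cB_\tau$, take the first point of $\Sigma$ approached to distance $10\rho$ on each side. Outside a null set of pairs, these two points are joined by a saddle connection of length $L\le3\tau$. The point $z$ is within $O(\rho)$ of it, and $\theta$ is within $O(\rho/L)$ of its direction. Each saddle connection thus accounts for measure $O(\rho^2)$, and Masur's bound gives $|\cB_\tau|\lesssim\rho^2\tau^2$.

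Next suppose that $v$, with cylinder $\cC$, is counted by $\nu_\tau$. Then $\theta$ is within $O(\rho/|v|)$ of the direction of $v$. As the pair is not free, $z$ is within $O(\rho\tau/|v|)$ of $\partial\cC$. Such pairs have measure $O(\rho^2\tau/|v|)$, and \eqref{masur} completes the proof of \eqref{bad}.

A pair in $\cB_{4T}$ is $\tau$-free and lies in $\cB_{2\tau}$ for some $\tau=2^it_0\le2T$. With $\chi$ as in the proof of Proposition \ref{fine},
\[
|F(\mu)|\lesssim\sum_{m\in\mathbb Z}(1+|m|)^{-10}\chi\big(\tau(\mu-\lambda)-m\big).
\]
Each summand involves only times $|t|\le\tau$. By \eqref{free} and \eqref{radial}, the integral of $|\la F(\sqrt H)u,u\ra|$ against $k\,dk$ is $O((\lambda/\tau)(1+\nu_\tau))$. Summing over $\tau$ with \eqref{bad}, we find that $\cB_{4T}$ contributes $O(\lambda\rho^2T)$ to \eqref{frame}.

\emph{The main term.} On the remaining pairs we use \eqref{free}. We then extend the integral of its right-hand side to all $z$ and $\xi$. By \eqref{radial} and \eqref{bad}, adding $\cB_{4T}$ costs $O(\lambda\rho^2T)$. Adding the points near $\Sigma$ costs $O((\lambda/T)\rho^2(1+\sum_v\rho/|v|))$, which is no larger. The integral in $\xi$ can now be done exactly, and gives
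\[
\Tr F(\sqrt H)=\sum_{|v|\le5T}\frac{\cA(v)}{2\pi}\int_0^\infty F(\mu)J_0(\mu|v|)\,\mu\,d\mu+O(\lambda\rho^2T).
\]
The term $v=0$ has been dropped; it is negligible because $\hat\Psi$ vanishes near $0$. Finally we insert $J_0(x)=\sqrt{2/(\pi x)}\cos(x-\pi/4)+O(x^{-3/2})$ and replace $\mu^{1/2}$ by $\lambda^{1/2}$. This yields $C_T$, with an error $O(\lambda^{-1/2})$ for each of the $O(T^2)$ vectors.
\end{proof}

\section{The Weyl remainder}

We now bound the sums over cylinders and collect the estimates.

\begin{lemma}\label{cyl}
For $t_0\le T\le T_1$, the function $g\mapsto\sup_{\Lambda\le\lambda\le2\Lambda}|C_T(\lambda,g)|$ has $L^6(\cG)$ norm $\lessapprox\Lambda^{3/5}$.
\end{lemma}
\begin{proof}
By \eqref{masur}, $|C_T|\lesssim(\Lambda T)^{1/2}$. This suffices when $T\le\Lambda^{1/5}$.

Suppose $T>\Lambda^{1/5}$. As a function of $\tilde g=(\lambda/\Lambda)^2g$, and after multiplication by a fixed cutoff, $C_T$ is the real part of
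\[
\Lambda^{1/2}T^{-3/2}\sum_{|v|\asymp T}\cA(v)\,\beta_v(\tilde g)\,e^{i\Lambda\sqrt{\tilde g(v,v)}},
\]
where the $\beta_v$ are bounded in $C_c^\infty$. Let $\delta$ be as in \eqref{param} and put $h=\delta^2=1/(\Lambda T)$. The phase depends only on the linear form $\tilde g(v,v)$. By nonstationary phase, the term indexed by $v$ is adapted to $(\omega,h,\delta)$ whenever $v\sim\omega$.

Group the terms by direction. By \eqref{dec} and Lemma \ref{sums}, the $L^6$ norm of the sum is $\lessapprox\Lambda^{1/2}T^{-1/2}$. Then \eqref{max} gives the bound
\[
(\Lambda T)^{1/6}\Lambda^{1/2}T^{-1/2}=\Lambda^{2/3}T^{-1/3}\le\Lambda^{3/5}.\qedhere
\]
\end{proof}

For $\Lambda\le\lambda\le2\Lambda$ we decompose
\[
R_g(\lambda)=\big(N_g-\varphi_{T_1}*N_g\big)(\lambda)+\sum_{t_0\le T=2^jt_0<T_1}\ \sum_i\Psi\big(T(\lambda-\lambda_i)\big)+\Big(\varphi_{t_0}*N_g(\lambda)-\frac{|X|}{4\pi}\lambda^2\Big).
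\]
Proposition \ref{fine} bounds the first term, and Lemma \ref{short} the last. The middle term is bounded by Proposition \ref{trace} and Lemma \ref{cyl}, since $T_1^2\le\Lambda^{3/5}$. We have proved the first assertion of the following theorem.

\begin{theorem}\label{main}
Let $X$ be a compact translation surface and $\cG$ a compact set of constant metrics of determinant one. For every $\epsilon>0$ and all large $\Lambda$,
\[
\Big(\int_{\cG}\ \sup_{\Lambda\le\lambda\le2\Lambda}|R_g(\lambda)|^6\,dg\Big)^{1/6}\le C_\epsilon\Lambda^{3/5+\epsilon}.
\]
Consequently, for almost every $A\in SL_2(\RR)$ we have $R_{AX}(\lambda)=O(\lambda^{3/5+\epsilon})$ for every $\epsilon>0$.
\end{theorem}
\begin{proof}[Proof of the second assertion]
By Chebyshev's inequality, the supremum exceeds $\Lambda^{3/5+2\epsilon}$ on a set of measure $O(\Lambda^{-6\epsilon})$. This is summable over dyadic $\Lambda$. Apply the Borel--Cantelli lemma, let $\epsilon$ tend to zero along a sequence, and exhaust the space of metrics by compact sets.
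\end{proof}

\begin{remark}
By Fubini's theorem, the bound holds for almost every surface with respect to any $SL_2(\RR)$-invariant probability measure on a stratum, in particular the Masur--Veech measure. In genus one it says that almost every lattice of covolume one has $\pi\lambda^2+O(\lambda^{3/5+\epsilon})$ points in the disc of radius $\lambda$ about the origin.
\end{remark}

\begin{remark}
The curvature of the cone comes from varying the metric in both of its two parameters. The argument therefore does not apply to the unfolding of a given rational polygon, nor to a one-parameter family of stretches.
\end{remark}

\end{document}
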